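\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
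\title{Cells of the $2$-Canonical Basis for the Classical Weyl Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the left, right and two-sided $p$-cells of the Weyl groups of types $B$, $C$ and $D$ at their bad prime $p=2$. They are the fibres of Steinberg's maps for the coadjoint representation of the Langlands dual group in characteristic two. The proof also gives the $2$-families explicitly and describes the left cells by relations of Knuth type.
\end{abstract}

\section{Introduction}

The Kazhdan--Lusztig cells of the classical Weyl groups were classified by D.~Barbasch and D.~Vogan \cite{BV} and, for types $B$ and $C$ in terms of domino tableaux, by D.~Garfinkle \cite{Gar}. A second, geometric, notion of cell is due to R.~Steinberg, who attached to each Weyl group element a nilpotent orbit and an orbital variety. In type $A$ both notions are given by the Robinson--Schensted correspondence \cite{St}. In the other classical types they differ, because only the special orbits correspond to Kazhdan--Lusztig cells; see \cite{McG} for the geometric side.

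In modular representation theory the Kazhdan--Lusztig basis is replaced by the $p$-canonical basis \cite{JW}, whose cells are called $p$-cells. No formula for this basis is known, but one can still ask for its cells. L.~T.~Jensen \cite{J1} answered this question in type $A$, and showed that in types $B$ and $C$ the $p$-cells refine the Kazhdan--Lusztig cells when $p>2$. For $p=2$ even this fails, already in rank three. The $2$-cells have been computed in small rank (see \cite{EJG}), and V.~Miemietz, M.~Roth and D.~Tubbenhauer \cite{MRT} recently found how the subregular and submaximal cells decompose in arbitrary rank.

We determine all the $2$-cells. Let $G^\vee$ be the group with the dual root system over $\overline{\mathbb F}_2$, and let $\mathfrak g^*$ be the dual of its Lie algebra. Let $B^\vee$ be a Borel subgroup. The inversions of $w\in W$ span a subspace $N(w)$ of $\mathfrak g^*$. Write $\cO(w)$ for the coadjoint orbit of a generic element of $N(w)$, and $\cV(w)$ for the closure of $B^\vee\cdot N(w)$.

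\begin{maintheorem}
In types $B_n$, $C_n$ and $D_n$, two elements $x,y\in W$ lie in the same two-sided $2$-cell if and only if $\cO(x)=\cO(y)$, and in the same left $2$-cell if and only if $\cV(x)=\cV(y)$. The two-sided $2$-cells are in bijection with all the nilpotent orbits in $\mathfrak g^*$. The irreducible representations in a two-sided cell are those attached to its orbit by the Springer correspondence.
\end{maintheorem}

Thus the two notions of cell, which part ways outside type $A$ in characteristic zero, agree again in characteristic two. Right cells are obtained by taking inverses. We do not treat odd primes or exceptional types, and our description of the cells is geometric rather than by an insertion algorithm.

The proof never computes the $2$-canonical basis beyond types $B_2$ and $D_4$. It rests on two positivity statements. The first concerns restriction to reflection subgroups. It comes from Smith theory \cite{Tr,LL,RW}, which G.~Williamson applied to reflection subgroups in \cite{Wi}. The second says that a heat kernel is a nonnegative combination of canonical basis elements. It replaces the positivity of A.~Joseph's Goldie rank polynomials \cite{Jo}. We combine these with the Perron--Frobenius theory of cells \cite{KM,J2} and with the compatibility of $p$-cells with parabolic subgroups \cite{J1,JP}. Our analysis of left cells follows the strategy of \cite{Gar} and of T.~Pietraho \cite{Pi}, in which the last box of a tableau is moved by induction and one further Knuth relation. The Springer correspondence that we need is due to T.~Xue \cite{X1,X2}.

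Section 2 fixes notation and states the main theorem. Section 3 develops special representations for the $2$-canonical basis, and Section 4 uses them to find the $2$-families. Section 5 describes the left cells by Knuth relations, and Section 6 completes the proof. The two positivity lemmas are proved in Section 7.

\section{Definitions and Preliminaries}

\subsection{$p$-Cells}\label{sec:cells}
Let $\Phi$ be a subsystem of a root system of type $B_n$ or $C_n$ in $V=\R^n$. Fix positive roots $\Phi^+$, and let $W$ be the Weyl group and $S$ the set of simple reflections. Let $G/B$ be the complex flag variety with root system $\Phi$. For $w\in W$ let $\cE_w$ be the indecomposable parity sheaf \cite{JMW} on the corresponding Schubert variety, with coefficients in $\mathbb F_2$. Set
\[
\theta_w=\sum_{u\in W}\dim H^*(\cE_w)_u\;u\ \in\ \R[W].
\]
This is the $2$-canonical basis with the Hecke parameter set to $1$. Rational coefficients give instead the Kazhdan--Lusztig basis $\theta^0_w$. We use the following properties \cite[Proposition 4.2]{JW}.
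\begin{itemize}
\item $\theta_w\in w+\sum_{u<w}\mathbb N u$ and $\theta_w\in\theta_w^0+\sum_{u<w}\mathbb N\theta^0_u$.
\item The structure constants of the basis $\{\theta_w\}$ are nonnegative.
\item The anti-involution $u\mapsto u^{-1}$ sends $\theta_w$ to $\theta_{w^{-1}}$.
\end{itemize}
By its definition, the basis is compatible with products and with automorphisms of the Dynkin diagram, and it contains $\sum_{u\in W_I}u$ for every $I\subset S$. We also need two computations from \cite[Section 5]{JW}. In type $B_2$ exactly one $\theta_w$ differs from $\theta_w^0$, and in type $D_4$ exactly four do. In each case $\theta_w-\theta^0_w$ is a single basis element $\theta^0_y$, and $\theta_y=\theta^0_y$.

Write $x\le_L w$ if $\theta_x$ occurs in $\theta_y\theta_w$ for some $y$, and define $\le_R$ and $\le_{LR}$ similarly. The equivalence classes are the left, right and two-sided $2$-cells, which we simply call \emph{cells}. By positivity, specializing the Hecke parameter has not changed them. A cell $\Gamma$ carries a module $M_\Gamma$ with basis $\{\theta_w\}_{w\in\Gamma}$. For a two-sided cell $\cc$ we have $M_\cc\cong\bigoplus_{E\in\cF(\cc)}\End(E)$. The sets $\cF(\cc)$ partition the irreducible representations of $W$ and are called \emph{families}.

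Give $\R[W]$ the inner product for which $W$ is orthonormal, and let $\{L_w\}$ be the basis dual to $\{\theta_w\}$. Then $L_w\in w+\sum_{u>w}\Z u$. Put
\[
\cC=\sum_w\R_{\ge0}\theta_w,\qquad \cP=\sum_w\R_{\ge0}L_w=\{h:\langle h,\cC\rangle\ge0\}.
\]
Both cones are stable under multiplication by $\cC$ on either side. Moreover $L_x$ occurs in some $\theta_yL_w$ exactly when $x\ge_Lw$. If $U$ is a union of two-sided cells which is closed upwards, then $\{L_w\}_{w\in U}$ spans the ideal $\bigoplus_{\cc\subset U}\bigoplus_{E\in\cF(\cc)}\End(E)$.

For an irreducible representation $E$, let $b(E)$ be the least $k$ such that $E$ occurs in the symmetric power $S^kV$.

\subsection{Reduced Bipartitions}\label{sec:bip}
When $\Phi$ has type $B_n$, $C_n$ or $D_n$ we write $W=W_n$ and $S=\{s_0,\dots,s_{n-1}\}$, where $s_i=(i,i+1)$ for $i\ge1$. The subgroup $W_k$ is generated by $s_0,\dots,s_{k-1}$. The irreducible representations $E_\lambda$ are labelled by bipartitions $\lambda=(\alpha;\beta)$ of $n$, with $(n;\emptyset)$ trivial and $(\emptyset;1^n)$ the sign. In type $D$ the pair is unordered. If $\alpha=\beta$ in type $D$, then $\lambda$ is called \emph{degenerate} and labels two representations $E^\pm_\lambda$.

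We regard $\lambda$ as a set of boxes $(i,j)_\alpha$ and $(i,j)_\beta$, where $i$ is the row. These boxes have \emph{weights} $2i-2$ and $2i-1$ respectively. A \emph{corner} is a removable box, and removing it gives a \emph{lower cover} of $\lambda$. Restriction from $W_n$ to $W_{n-1}$ is multiplicity free and is given by the lower covers.

\begin{definition}
The following pairs of boxes are \emph{twins}. The first box of each pair is the \emph{preferred} one.
\[
B_n:\ (i,j)_\alpha,\ (i,j+1)_\beta\qquad
C_n:\ (i,j)_\beta,\ (i+1,j)_\alpha\qquad
D_n:\ (i,j)_\alpha,\ (i,j)_\beta .
\]
Let $\lambda^*$ be the bipartition obtained from $\lambda$ as follows: whenever $\lambda$ contains exactly one box of a pair of twins, replace that box by the preferred one. We call $\lambda$ \emph{reduced} if $\lambda=\lambda^*$.
\end{definition}

So $\lambda$ is reduced when $\alpha_i+1\ge\beta_i$ for all $i$ in type $B$, when $\beta_i\ge\alpha_{i+1}$ for all $i$ in type $C$, and when $\alpha\supset\beta$ in type $D$. In type $D$ we have $\lambda^*=(\alpha\cup\beta;\alpha\cap\beta)$, and we always write a nested pair with the larger partition first. If $\mu$ is reduced, then $b(E_\mu)$ is the total weight of its boxes, which we denote by $b(\mu)$. The following facts come directly from the definitions.
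\begin{enumerate}
\item[(B1)] If $c$ is a corner of $\lambda$, then $(\lambda-c)^*$ is a lower cover of $\lambda^*$. Two distinct corners give the same lower cover of $\lambda^*$ exactly when they are twins.
\item[(B2)] Two distinct bipartitions have at most one common lower cover.
\item[(B3)] If $\mu$ is reduced and $c$ is a corner, then $\mu-c$ is reduced, unless $c$ is the preferred member of a pair of twin corners.
\item[(B4)] If $\mu$ and $\nu$ are reduced and $E_\nu\subset\Res E_\mu$, then $\nu$ is a lower cover of $\mu$ as an ordered pair, also in type $D$.
\end{enumerate}

\subsection{Geometric Cells}
Let $G^\vee$ be the simply connected group over $\overline{\mathbb F}_2$ with root system $\Phi^\vee$. Let $B^\vee$ be the Borel subgroup given by the positive roots, and $\cB$ the flag variety. Let $\fu\subset\mathfrak g^*$ be the annihilator of the Lie algebra of $B^\vee$. It is a sum of weight lines $\fu_\gamma$, one for each positive root $\gamma$ of $G^\vee$. As a module for the Borel subgroup, it does not depend on the isogeny type. The nilpotent cone is $\cN=G^\vee\cdot\fu$, and $\cB_\xi$ denotes the fibre of $G^\vee\times_{B^\vee}\fu\to\cN$ over $\xi$.

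\begin{theorem}[T.~Xue \cite{X1,X2}]\label{thm:xue}
Let $\Phi$ be of type $B_n$, $C_n$ or $D_n$.
\begin{enumerate}
\item The cone $\cN$ has finitely many orbits, and $\dim\cB_\xi=\frac12(\dim\cN-\dim G^\vee\xi)$. The map $G^\vee\times_{B^\vee}\fu\to\cN$ is the restriction of a small proper map to $\mathfrak g^*$ which is generically a $W$-covering. This identifies $\Ql[W]$ with the endomorphism algebra of the Springer sheaf. It gives a bijection between the irreducible representations of $W$ and the pairs consisting of an orbit and an irreducible equivariant local system. The zero orbit corresponds to the sign.
\item The representations attached to trivial local systems are the $E_\mu$ with $\mu$ reduced. For any $\lambda$, the representations $E_\lambda$ and $E_{\lambda^*}$ are attached to the same orbit.
\end{enumerate}
\end{theorem}

In the language of \cite{X2}, reduced bipartitions correspond to distinguished symbols, and $\lambda$ and $\lambda^*$ have similar symbols. For $w\in W$ define
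\[
N(w)=\bigoplus_{\gamma>0,\ w\gamma<0}\fu_\gamma,\qquad \cV(w)=\overline{B^\vee\cdot N(w)},
\]
and let $\cO(w)$ be the orbit which is dense in $G^\vee\cdot N(w)$. We can now state our result.

\begin{theorem}\label{thm:main}
Let $\Phi$ be of type $B_n$, $C_n$ or $D_n$, and let $x,y\in W$.
\begin{enumerate}
\item We have $x\sim_{LR}y$ if and only if $\cO(x)=\cO(y)$. This gives a bijection from the two-sided cells to the nilpotent orbits in $\mathfrak g^*$.
\item The family of a two-sided cell consists of the representations attached to its orbit.
\item We have $x\sim_Ly$ if and only if $\cV(x)=\cV(y)$. The two-sided cell whose family contains $E_\mu$, with $\mu$ reduced, consists of $\dim E_\mu$ left cells.
\end{enumerate}
\end{theorem}

\begin{example}
In type $C_3$ the only bipartitions which are not reduced are $(21;\emptyset)$ and $(111;\emptyset)$. Their reductions are $(2;1)$ and $(1;11)$. Hence there are $8$ two-sided cells, of sizes $1,13,9,1,9,10,4,1$, and $17$ left cells. The Kazhdan--Lusztig basis has $6$ two-sided cells and $14$ left cells.
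\end{example}

\section{Special Representations}

In this section $\Phi$ is any root system as in Section \ref{sec:cells}. For a coweight $\chi$ of $\Phi$, the roots $\gamma$ with $\langle\gamma,\chi\rangle$ even form a subsystem. We call a subsystem \emph{admissible} if it is obtained from $\Phi$ by finitely many steps of this kind. Every standard parabolic subsystem $\Phi_I$ is admissible: start from a coweight vanishing exactly on $\Phi_I$, and halve it after each step. We will use two lemmas whose proofs are postponed to Section \ref{sec:tech}.

\begin{lemma}\label{lem:smith}
Let $\Phi'$ be admissible, with Weyl group $W'$ and $2$-canonical basis $\{\theta'_z\}$. Let $x\in W$ satisfy $x^{-1}(\Phi'\cap\Phi^+)\subset\Phi^+$. Then for every $w\in W$, the part of $\theta_w$ supported on $W'x$ is a nonnegative combination of the elements $\theta'_zx$.
\end{lemma}

\begin{lemma}\label{lem:heat}
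If $v,v'\in V$ are dominant, then $\sum_{u\in W}e^{\langle uv,v'\rangle}u$ lies in $\cC$. The same holds for the cone spanned by the Kazhdan--Lusztig basis.
\end{lemma}

\subsection{Parabolic Subgroups}
Let $I\subset S$. Write $w=zx$ with $z\in W_I$ and $x$ minimal in $W_Ix$, and call $z$ the \emph{left part} of $w$ in $W_I$. The \emph{right part} is defined symmetrically. A \emph{$W_I$-piece} is a set $\Gamma'x$, where $\Gamma'$ is a left cell of $W_I$ and $x$ is minimal in $W_Ix$. The next result is essentially contained in \cite{J1,JP}.

\begin{proposition}\label{prop:par}
Keep the above notation.
\begin{enumerate}
\item Every left cell $\Gamma$ of $W$ is a disjoint union of $W_I$-pieces $\Gamma'x$, and $\Res M_\Gamma$ is the sum of the corresponding modules $M_{\Gamma'}$.
\item The elements whose left part lies in a given right cell $\Gamma'$ of $W_I$ form a union of right cells. The sum of their modules is $\Ind M_{\Gamma'}$. The same holds with left and right exchanged.
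\item The element $L_{zx}$ is supported on cosets $W_Ix'$ with $x'\ge x$, and its part on $W_Ix$ is $L_zx$. It lies in $J\,\R[W]$, where $J\subset\R[W_I]$ is spanned by the $L_y$ with $y\ge_{LR}z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The element $\theta_{zx}$ occurs in $\theta_z\theta_x$. Restrict this product to each coset and apply Lemma \ref{lem:smith}, which rules out cancellation. We find that $\theta_{zx}$ is supported on cosets $W_Ix'$ with $x'\le x$, and that its part on $W_Ix$ is $\theta_zx$. We also find that its part on any coset involves only elements $\theta_yx'$ with $y\le_Rz$.

The first two statements show that, for $y\in W_I$, the coefficient of $\theta_{z'x}$ in $\theta_y\theta_{zx}$ equals that of $\theta_{z'}$ in $\theta_y\theta_z$, and that all other terms belong to lower cosets. This gives (1). Now let $Z\subset W_I$ be closed downwards for $\le_R$. By the third statement and a dimension count, the $\theta_{zx}$ with $z\in Z$ span the right ideal of $\R[W]$ generated by $\{\theta_z\}_{z\in Z}$. This gives (2), and (3) follows by duality.
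\end{proof}

In particular the left descent set is constant on right cells.

\subsection{Perron--Frobenius Theory}
Let $A=\sum_w\theta_w$. It acts as a symmetric operator on every orthogonal representation. The argument below is of the kind used in \cite{KM,J2}.

\begin{proposition}\label{prop:pf}
Let $\cc$ be a two-sided cell. Among the eigenvalues of $A$ on $\bigoplus_{E\in\cF(\cc)}E$, counted with multiplicity, there is only one of largest modulus, and it is positive. Call it $r_\cc$, and let $E_\cc$ be the representation in which it occurs.
\begin{enumerate}
\item Distinct left cells in $\cc$ are incomparable. Each of their modules contains $E_\cc$ exactly once, so there are $\dim E_\cc$ of them.
\item Every left cell in $\cc$ meets every right cell in $\cc$.
\item Let $h\in\cP$, and suppose that $\cc$ is minimal among the cells containing an element $w$ with $\langle h,\theta_w\rangle>0$. Then $h$ acts nontrivially on $E_\cc$.
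\end{enumerate}
\end{proposition}

\begin{proof}
The operator $h\mapsto AhA$ on $M_\cc$ has a strictly positive matrix. Its eigenvalues are the products of two eigenvalues of $A$ on the same $E\in\cF(\cc)$. The Perron--Frobenius theorem gives the uniqueness of $r_\cc$. It also gives strictly positive eigenvectors in $M_\cc$ and in its dual, both lying in the $E_\cc$-component. They are eigenvectors for left multiplication by $A$, with eigenvalue $r_\cc$, so $r_\cc>0$.

A nonnegative matrix with strictly positive eigenvectors on both sides is a direct sum of irreducible blocks, all with the same spectral radius. Here the blocks are the left cells, and $r_\cc$ is a simple eigenvalue of each. This proves (1), and the same holds for right cells.

If $\Gamma$ is a left cell and $\Gamma'$ is a right cell, then the span of $\Gamma\cap\Gamma'$ projects into a single line of $\End(E_\cc)$. There are $(\dim E_\cc)^2$ pairs of cells, and their projections span $\End(E_\cc)$. This proves (2). In (3), $h$ defines a linear form on $M_\cc$ which is positive on the positive eigenvector.
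\end{proof}

We call $E_\cc$ the \emph{special representation} of $\cc$.

\begin{lemma}\label{lem:eta}
Suppose that the left part of $w$ in $W_I$ lies in the two-sided cell $\cc'$ of $W_I$. Then there is $\eta\in\cP$ such that:
\begin{enumerate}
\item $\eta$ is a combination of the $L_u$ with $u\ge_Lw$, and $\langle\eta,\theta_w\rangle>0$;
\item the left $W_I$-module generated by $\eta$ is a multiple of $E_{\cc'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=zx$. The ideal spanned by the $\theta_y$ with $y\le_{LR}z$ contains an element acting as the identity on the dual of $M_{\cc'}$. Those $\theta_y$ with $y\notin\cc'$ act by zero. So we can choose $y\in\cc'$ such that $\theta_yL_z$ has nonzero image in this dual.

By Proposition \ref{prop:par}(3), the left $W_I$-module generated by $\theta_yL_w$ involves only the family $\cF(\cc')$. Put $A_I=\sum_{u\in W_I}\theta_u$. Then
\[
\eta=\lim_{k\to\infty}(A_I/r_{\cc'})^k\,\theta_yL_w
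\]
exists, lies in $\cP$, and satisfies (2). By Proposition \ref{prop:par}(3) again, $\langle\eta,\theta_w\rangle$ is the coefficient of $L_z$ in $\lim(A_I/r_{\cc'})^k\theta_yL_z$. This coefficient is positive, because $A_I$ acts on the left cell of $z$ by a strictly positive matrix of spectral radius $r_{\cc'}$.
\end{proof}

\begin{proposition}\label{prop:res}
Let $E\in\cF(\cc)$, and suppose that the restriction of $E$ to $W_I$ has a constituent in $\cF(\cc')$. Then $E_{\cc'}\subset\Res E_\cc$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:par}(1), some $w\in\cc$ has its left part in $\cc'$. The element $\eta$ of Lemma \ref{lem:eta} acts nontrivially on $E_\cc$, by Proposition \ref{prop:pf}(3). Hence so does the central idempotent of $\R[W_I]$ belonging to $E_{\cc'}$.
\end{proof}

\subsection{Degrees}
For $0\neq h\in\R[W]$, let $d(h)$ be the least $k$ such that $h$ acts nontrivially on $S^kV$. It is the minimum of $b(E)$ over the $E$ on which $h$ acts nontrivially. Put $d(w)=d(L_w)$.

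\begin{proposition}\label{prop:deg}
If $0\ne h\in\cP$, then $d(h)$ is the minimum of $d(w)$ over the $L_w$ occurring in $h$. If $w\le_{LR}x$ then $d(w)\le d(x)$. If $w\in\cc$ then $d(w)=b(E_\cc)$.
\end{proposition}

\begin{proof}
Write $h=\sum h(u)u$. Then
\[
\sum_uh(u)e^{\langle uv,v'\rangle}=\sum_{k\ge0}\frac1{k!}\langle h\cdot v^k,v'^{\,k}\rangle ,
\]
and the first nonzero term on the right has $k=d(h)$. If $h\in\cP$, Lemma \ref{lem:heat} says that the left side is nonnegative for dominant $v,v'$. Letting $v$ tend to $0$ along a ray, we see that the first nonzero term is also nonnegative there. Such terms cannot cancel in a sum, which proves the first assertion.

If $w\le_{LR}x$, then $L_x$ occurs in some $\theta_yL_w\theta_{y'}$, so $d(x)\ge d(w)$. Finally let $w\in\cc$. The ideal $\End(E_\cc)$ lies in the span of the $L_x$ with $x\ge_{LR}w$, so $b(E_\cc)\ge d(w)$. Lemma \ref{lem:eta} with $I=S$ gives $b(E_\cc)=d(\eta)\le d(w)$.
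\end{proof}

For $E\in\cF(\cc)$ put $d(E)=b(E_\cc)$. Then $d(E)\le b(E)$, and the $L_w$ with $d(w)\ge k$ span the ideal
\[
J_k=\bigoplus_{d(E)\ge k}\End(E).
\]
Propositions \ref{prop:pf} and \ref{prop:deg} hold, with the same proofs, for the Kazhdan--Lusztig basis. Its families are Lusztig's families. In each of them, Lusztig's special representation is the only member with minimal $b$, and it occurs once in $S^bV$ \cite[Chapters 4 and 5]{Lu}. So it agrees with the special representation defined above.

\begin{proposition}\label{prop:ind}
Let $\Phi'$ be admissible. Let $\cF'$ be one of Lusztig's families for $W'$, with special member $E'_0$, and put $k=b(E_0')$.
\begin{enumerate}
\item If $E'\in\cF'$ and $E\subset\Ind_{W'}^WE'$, then $d(E)\ge k$.
\item The unique constituent $E$ of $\Ind_{W'}^WE'_0$ with $b(E)=k$ is special.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cP_0'\subset\R[W']$ be the cone spanned by the dual Kazhdan--Lusztig basis. By Lemma \ref{lem:smith}, the restriction of $\theta_w$ to $W'$ is a nonnegative combination of Kazhdan--Lusztig basis elements. Hence $\cP'_0\subset\cP$.

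The ideal $\End(E')$ of $\R[W']$ lies in the span of the elements $h\in\cP_0'$ with $d(h)\ge k$. By Proposition \ref{prop:deg} these elements lie in $J_k$. Since $\End(E')$ acts nontrivially on $E$, this proves (1).

For (2), apply Lemma \ref{lem:eta} to the Kazhdan--Lusztig basis of $W'$, with $I$ the set of all its simple reflections. We obtain a nonzero $\eta\in\cP'_0\cap\End(E'_0)$, and $d(\eta)=k$. Expand $\eta$ in the basis $\{L_w\}$. All cells which occur have $d\ge k$, and some have $d=k$. Let $\cc$ be minimal among the latter. It is then minimal among all cells which occur, so $\eta$ acts nontrivially on $E_\cc$. Therefore $E_\cc\subset\Ind E_0'$ and $b(E_\cc)=k$.
\end{proof}

Applying (2) to the sign representations of Young subgroups shows that every irreducible representation of a symmetric group is special. So in type $A$ all families are singletons.

\section{Families}

From now until the end of Section \ref{sec:geom}, $\Phi$ has type $B_n$, $C_n$ or $D_n$.

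\begin{lemma}\label{lem:lower}
For every $\lambda$ we have $d(E_\lambda)\ge b(\lambda^*)$. If $\mu$ is reduced, then $E_\mu$ is special; when $\mu$ is degenerate, this holds for both $E_\mu^\pm$.
\end{lemma}

\begin{proof}
Cut $\lambda=(\alpha;\beta)$ into bipartitions $\lambda_j$, of sizes $n_j$, as follows. In types $C$ and $D$, let $\lambda_j$ consist of the $j$th columns of $\alpha$ and $\beta$, and take $\Phi'=\prod C_{n_j}$ or $\prod D_{n_j}$ respectively. In type $B$, let $\lambda_0$ consist of the first column of $\beta$. For $j\ge1$ let $\lambda_j$ consist of the $j$th column of $\alpha$ and the $(j+1)$st column of $\beta$, and take $\Phi'=B_{n_0}\times\prod_{j\ge1}D_{n_j}$.

These subsystems are admissible, since a single step passes from $C_{k+l}$ to $C_k\times C_l$, from $B_{k+l}$ to $B_k\times D_l$, and from $D_{k+l}$ to $D_k\times D_l$. By the Littlewood--Richardson rule, the restriction of $E_\lambda$ to $W'$ contains $E'=\boxtimes_jE_{\lambda_j}$, for some choice of signs in the degenerate factors.

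Each $\lambda_j$ has the form $(1^p;1^q)$. By Lusztig's description of families in terms of symbols \cite[Chapter 4]{Lu}, the following hold. In type $D$ such a representation is always special in his sense, and so is the sign representation $E_{\lambda_0}$. In type $C$ it is special if $p\le q+1$. Otherwise the special member of its family is $(1^{q+1};1^{p-1})$.

Twins always lie in the same $\lambda_j$. It follows that the special member $E_0'$ of the family of $E'$ is the representation obtained by cutting up $\lambda^*$ in the same way. Hence $b(E'_0)=b(\lambda^*)$, and Proposition \ref{prop:ind} gives both assertions.
\end{proof}

\begin{theorem}\label{thm:fam}
The special representations are the $E_\mu$ with $\mu$ reduced. Every other $E_\lambda$ lies in the family of $E_{\lambda^*}$.
\end{theorem}

\begin{proof}
We use induction on $n$. All representations have reduced labels in types $B_1$, $C_1$, $D_2$ and $D_3$, so there Lemma \ref{lem:lower} suffices.

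\medskip
{\it Step 1: two small cases.}
In rank two, the dual basis differs from the dual Kazhdan--Lusztig basis in only one element. So $\dim J_2$ exceeds its Kazhdan--Lusztig counterpart by at most $1$. The function $d(E)$ is at least its Kazhdan--Lusztig counterpart, by Proposition \ref{prop:ind}(1) with $\Phi'=\Phi$. The representations $(11;\emptyset)$ and $(\emptyset;2)$ both lie in Lusztig's family of $(1;1)$. One of them is reduced, so it has $d=2$ and accounts for the possible increase. The other one, which we call $F$, therefore has $d(F)=1$. So $F$ lies in the family of $(1;1)$, and the theorem holds in rank two.

In type $D_4$, $\dim J_4$ exceeds its Kazhdan--Lusztig counterpart by at most $4$. The representation $(2;11)$ has dimension $6$ and $b=4$, and it lies in Lusztig's family of $(21;1)$, which has $b=3$. Hence it is not special.

\medskip
Now let $n\ge3$, with $n\ge4$ in type $D$. Let $E_\lambda\in\cF(\cc)$ and write $E_\cc=E_\mu$. By induction and Proposition \ref{prop:res},
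\begin{equation}\label{eq:cover}
E_{(\lambda-c)^*}\subset\Res E_\mu\quad\text{for every corner $c$ of }\lambda .
\end{equation}
Call $\lambda$ \emph{narrow} if it has either one corner, or just two corners which are twins. In the second case $\lambda$ consists of two rectangles and is reduced. So the narrow bipartitions which are not reduced are
\begin{equation}\label{eq:rect}
(\emptyset;a^i)\text{ with }a\ge2\text{ in type }B,\qquad (a^i;\emptyset)\text{ with }i\ge2\text{ in type }C.
\end{equation}
In type $D$ every narrow pair is nested.

\medskip
{\it Step 2: $\mu$ is reduced.}
Suppose not, and apply \eqref{eq:cover} with $\lambda=\mu$. In types $B$ and $C$, each $(\mu-c)^*$ is a common lower cover of $\mu$ and $\mu^*$. By (B1) and (B2), $\mu$ is narrow and its only lower cover is reduced. By \eqref{eq:rect} this forces $n=2$.

In type $D$, let $\mu=(\alpha;\beta)$ be a pair which is not nested. In any nested lower cover of $\mu$, the smaller partition is $\alpha\cap\beta$ and the larger is $\alpha$ or $\beta$. Let $c$ be a corner of $\alpha$. Applying this to $(\mu-c)^*$ gives $c\notin\beta$, and then $(\alpha-c)\cup\beta=\beta$. So $\alpha$ has only one corner $c$, and $\alpha-c=\alpha\cap\beta$. The same holds for $\beta$. The only two distinct rectangles which agree after removing their corners are $(2)$ and $(11)$, and this case was excluded in Step 1.

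\medskip
{\it Step 3: the possible exceptions.}
If $\lambda$ is reduced, then $E_\lambda=E_\cc$ by Lemma \ref{lem:lower}. Suppose that $\lambda$ is not reduced and that $\mu\neq\lambda^*$. By \eqref{eq:cover}, (B1), (B2) and (B4), $\lambda$ is narrow. So it is one of the rectangles \eqref{eq:rect}, and $\mu$ is obtained by adding a box to $\nu=(\lambda-c)^*$.

The restriction of $E_\lambda$ to the symmetric group $S_n$ is the Specht module of shape $(a^i)$. By Proposition \ref{prop:res} it occurs in the restriction of $E_\mu$. By the Littlewood--Richardson rule, the two partitions of $\mu$ are then complementary in the rectangle $(a^i)$. Also $b(\mu)\ge b(\lambda^*)$, by Lemma \ref{lem:lower}.

In type $C$ we have $\lambda^*=(a;a^{i-1})$ and $\nu=(a;a^{i-2},a-1)$. Complementarity forces $\mu=(a,1;a^{i-2},a-1)$. The box $\mu-\nu$ has weight $2$ and the box $\lambda^*-\nu$ has weight $2i-3$. Hence $i=2$.

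In type $B$ we have $\lambda^*=((a-1)^i;1^i)$ and $\nu=((a-1)^{i-1},a-2;1^i)$. Complementarity forces $\mu=((a-1)^{i-1},a-2;2,1^{i-1})$. The two boxes now have weights $1$ and $2i-2$. Hence $i=1$.

We are left with the following cases.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&\lambda&\mu&\mu'&F&\sigma\\ \hline
C,\ a\ge2&(a,a;\emptyset)&(a,1;a-1)&(a,a-1;1)&(11;\emptyset)&(a-1,a-1)\\
B,\ a\ge3&(\emptyset;a)&(a-2;2)&(1;a-1)&(\emptyset;2)&(a-2)
\end{array}
\]
Here $\mu$ and $\mu'$ are the only bipartitions with reduction $\mu$; they may coincide. The argument just given applies to every member of $\cF(\cc)$. Therefore $\cF(\cc)\subset\{E_\lambda,E_\mu,E_{\mu'}\}$.

\medskip
{\it Step 4: the exceptions do not occur.}
Let $M$ be a representation of $W$, and restrict it to $W_2\times S_{n-2}$. Let $\varepsilon(M)$ be the multiplicity of $F\boxtimes S^\sigma$ minus that of $E_{(1;1)}\boxtimes S^\sigma$, where $S^\sigma$ is the Specht module. By Step 1 and Proposition \ref{prop:pf}(1), a left cell module of $W_2$ which contains $F$ also contains $E_{(1;1)}$. It contains $F$ only once, since $\dim F=1$. So Proposition \ref{prop:par}(1) gives $\varepsilon(M_\cc)\le0$.

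The multiplicity of $E_{(\gamma';\delta')}\boxtimes S^\sigma$ in $E_{(\gamma;\delta)}$ is the coefficient of the Schur function $s_\sigma$ in $s_{\gamma/\gamma'}s_{\delta/\delta'}$. The products for $F$ and for $(1;1)$ are as follows.
\[
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{\text{type }C}&\multicolumn{2}{c}{\text{type }B}\\
&F&(1;1)&F&(1;1)\\ \hline
\lambda&s_{(a-1,a-1)}&0&s_{a-2}&0\\
\mu&s_{a-1}^2&s_{a-1}s_{a-2}s_1&s_{a-2}&s_{a-3}s_1\\
\mu'&s_{(a-1,a-2)}s_1&s_{(a-1,a-1)}+s_{(a,a-2)}&s_1s_{a-3}&s_{a-2}
\end{array}
\]
Every nonzero entry contains $s_\sigma$ exactly once. Hence $\varepsilon(E_\mu)=\varepsilon(E_{\mu'})=0$ and $\varepsilon(E_\lambda)=1$. This gives $\varepsilon(M_\cc)=\dim E_\lambda>0$, a contradiction.
\end{proof}

We call the reduced bipartition $\mu$ with $E_\cc=E_\mu$ the \emph{shape} of $\cc$, and also of its elements and of its one-sided cells. In type $D$ a degenerate shape belongs to two cells, which are exchanged by the diagram automorphism.

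\section{Knuth Relations}

A \emph{$W_I$-move} replaces an element by another element of the same $W_I$-piece. Moves preserve left cells, by Proposition \ref{prop:par}(1). Suppose $I=\{s,t\}$ has type $A_2$. The left cells of $W_I$ with more than one element are $\{s,ts\}$ and $\{t,st\}$. The resulting nontrivial move is the \emph{Knuth relation} $y\mapsto y^*$. It is defined when exactly one of $s,t$ is a left descent of $y$, and then exactly the other is a left descent of $y^*$.

\begin{definition}
A reduced bipartition is \emph{split} if it has a pair of twin corners and is not degenerate.
\end{definition}

\begin{theorem}\label{thm:knuth}
Let $\cc$ be a two-sided cell of shape $\mu$.
\begin{enumerate}
\item If $\mu$ is not split, then two elements of $\cc$ lie in the same left cell if and only if their right parts in $W_{n-1}$ do.
\item If $\mu$ is split, then any two elements of a left cell in $\cc$ are joined by a sequence of $W_{n-1}$-moves and Knuth relations for $\{s_{n-2},s_{n-1}\}$.
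\end{enumerate}
\end{theorem}

Write $\mu_k(w)$ for the shape of the left part of $w$ in $W_k$. It is constant on right cells, by Proposition \ref{prop:par}(2). By Proposition \ref{prop:res} and (B4), $\mu_{k-1}(w)$ is a lower cover of $\mu_k(w)$. We need one lemma.

\begin{lemma}\label{lem:piece}
Let $\Gamma$ be a left cell of $W_m$ of shape $\kappa$. Suppose that $\kappa$ has twin corners $t,t'$, with $t$ preferred. Then the elements $w\in\Gamma$ with $\mu_{m-1}(w)=\kappa-t'$ form a single $W_{m-1}$-piece.
\end{lemma}

\begin{proof}
By Propositions \ref{prop:par}(1) and \ref{prop:pf}(1), the number of such pieces is the multiplicity of $E_{\kappa-t'}$ in $\Res M_\Gamma$. Every constituent of $M_\Gamma$ has reduction $\kappa$. The only way to add a box to $\kappa-t'$ and obtain a bipartition with reduction $\kappa$ is to add $t'$. So only the special constituent of $M_\Gamma$ contributes. It occurs once, and it contributes once.
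\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knuth}]
(1) Let $\Gamma'$ be a left cell of $W_{n-1}$. By Proposition \ref{prop:par}(2), the elements of $\cc$ with right part in $\Gamma'$ form a union of left cells. The number of these cells is the multiplicity of $E_\cc$ in $\Ind M_{\Gamma'}$. As $\mu$ is not split, (B3) shows that $\Res E_\cc$ is a sum of distinct special representations. So this multiplicity is at most one.

(2) Let $t,t'$ be twin corners of $\mu$, with $t$ preferred, and let $\Gamma\subset\cc$ be a left cell. By Lemma \ref{lem:piece}, $\Gamma$ has exactly one $W_{n-1}$-piece of shape $\mu-t'$. Let $P$ be any other piece, of shape $\mu'=\mu-c$. We will find a Knuth relation leading from $P$ to the piece of shape $\mu-t'$.

The boxes $t,t'$ are still corners of $\mu'$. By Lemma \ref{lem:piece}, the set
\[
Q=\{y\in P:\mu_{n-2}(y)=\mu'-t'\}
\]
is a single $W_{n-2}$-piece. The reflection $s_{n-1}$ commutes with $W_{n-2}$. Hence it is a left descent of all elements of $Q$ or of none.

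Put $\nu=\mu'-t-t'$. This is a reduced bipartition of size at least $1$, and at least $2$ in type $D$. The boxes $t$ and $t'$ lie in different components of $\mu'$. So the restriction of $E_{\mu'}$ to $W_{n-3}\times\langle s_{n-2}\rangle$ contains both $E_\nu\boxtimes\mathrm{triv}$ and $E_\nu\boxtimes\mathrm{sgn}$. If $\mu'$ is degenerate, this holds with suitable signs on the two copies of $E_\nu$.

By Proposition \ref{prop:par}(1), $P$ therefore contains elements with $\mu_{n-3}=\nu$ which have $s_{n-2}$ as a left descent, and also such elements which do not. All of them lie in $Q$. So one of them, say $y$, has exactly one of $s_{n-2},s_{n-1}$ as a left descent.

Consider $y^*\in\Gamma$. As $s_{n-2}$ and $s_{n-1}$ commute with $W_{n-3}$, we have $\mu_{n-3}(y^*)=\nu$. Hence $\mu_{n-1}(y^*)$ is either $\mu-t'$, as desired, or $\mu'$. Suppose that it is $\mu'$. Then $\mu_{n-2}(y^*)=\mu'-t'$. We claim that some $y_1\in Q$ has $s_{n-1}$ as a left descent if and only if $y^*$ does. This is a contradiction, because $s_{n-1}$ is a left descent of exactly one of $y$ and $y^*$.

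\smallskip
{\it Case 1: $c$ belongs to a pair of twin corners of $\mu$.} By Lemma \ref{lem:piece}, $P$ is the only piece of $\Gamma$ of shape $\mu'$. So $y^*\in Q$, and we take $y_1=y^*$.

\smallskip
{\it Case 2: it does not.} If $\mu'$ is degenerate, apply the diagram automorphism to $y^*$ if necessary, so that the left parts of $y$ and $y^*$ in $W_{n-1}$ lie in the same two-sided cell $\cc'$. This changes neither the two-sided cell of $y^*$, nor $\mu_{n-2}(y^*)$, nor whether $s_{n-1}$ is a left descent. For nondegenerate $\mu'$ the two left parts lie in the same cell $\cc'$ automatically.

By Proposition \ref{prop:pf}(2), there is $y_1\in P$ whose left part in $W_{n-1}$ lies in the same right cell $\Gamma'$ as that of $y^*$. By (B1), $E_{\cc'}$ is the only constituent of $\Res E_\cc$ in $\cF(\cc')$. So $E_\cc$ occurs once in $\Ind M_{\Gamma'}$, and Proposition \ref{prop:par}(2) gives $y_1\sim_Ry^*$. Thus $y_1$ and $y^*$ have the same left descents and the same $\mu_{n-2}$. In particular $y_1\in Q$, which proves the claim.
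\end{proof}

\section{Geometric Cells}\label{sec:geom}

We first record two consequences of Steinberg's construction. In characteristic zero they are standard; see \cite{KL,CG}. Write $E_\cO$ for the representation attached to the trivial local system on an orbit $\cO$.

\begin{lemma}\label{lem:stein}
Let $\cO$ be a nilpotent orbit and let $\xi\in\cO$.
\begin{enumerate}
\item We have $b(E_\cO)=\dim\cB_\xi$.
\item The number of distinct varieties $\cV(w)$ with $\cO(w)=\cO$ is $\dim E_\cO$. In particular $\cO$ is of the form $\cO(w)$.
\item There are elements $T_w\in\Ql^\times w+\sum_{u>w}\Ql u$ with the following property. For every closed union of orbits $Y$, the $T_w$ with $\cO(w)\subset Y$ span the sum of the ideals $\End(E)$, over all $E$ attached to orbits in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stalk of the Springer sheaf at $0$ is the coinvariant algebra $H^*(\cB)$. Its $E_\cO$-isotypic part is given by the stalk of the intersection complex of $\overline\cO$, placed so as to begin in degree $2\dim\cB_\xi$. This proves (1).

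Let $Z$ be the fibre product of two copies of $G^\vee\times_{B^\vee}\fu$ over $\cN$. Its irreducible components $Z_y$ are the closures of the conormal bundles of the $G^\vee$-orbits in $\cB\times\cB$. They all have dimension $\dim\cN$. We have $N(w)=\fu\cap w^{-1}w_0\fu$. So $\cO(w)$ is the dense orbit in the image of $Z_{w^{-1}w_0}$, and by symmetry also in that of $Z_{w_0w}$.

By the dimension formula of Theorem \ref{thm:xue}, the components of $Z$ lying densely over $\cO$ correspond to the orbits of the centralizer of $\xi$ on pairs of top-dimensional components of $\cB_\xi$. Recording only one member of the pair amounts to recording $\cV(w)$. So the varieties in (2) correspond to the orbits of the centralizer on the top-dimensional components of $\cB_\xi$. The number of these orbits is $\dim E_\cO$.

The endomorphism algebra $\Ql[W]$ of the Springer sheaf is the top Borel--Moore homology of $Z$, which has the basis $\{[Z_y]\}$. The classes $[Z_y]$ lying over $Y$ span the endomorphisms which vanish outside $Y$. These form the sum of ideals in (3). An element $y\in W$ acts by the correspondence obtained by closing up the graph of its action on the generic $W$-covering, and then restricting to $\cN$. This graph lies over the orbit of relative position $y$ in $\cB\times\cB$. Hence $y$ is a combination of the $[Z_{y'}]$ with $y'\le y$. Both sets are bases, so the transition matrix is triangular with nonzero diagonal. We may therefore take $T_w=w_0\,[Z_{w_0w}]$.
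\end{proof}

For $z\in W_I$, let $N_I(z)\subset\fu_I$ and $\cV_I(z)\subset\fu_I$ be the objects defined by the Levi subgroup $L$ of type $I$. Let $B_L=B^\vee\cap L$.

\begin{lemma}\label{lem:compat}
Let $z\in W_I$.
\begin{enumerate}
\item If $z$ is the right part of $w$, then $\cV_I(z)$ is determined by $\cV(w)$.
\item If $x$ is minimal in $W_Ix$, then $\cV(zx)$ is determined by $x$ and $\cV_I(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection $\fu\to\fu_I$ is $B^\vee$-equivariant, with $B^\vee$ acting on $\fu_I$ through $B_L$. It maps $N(w)$ onto $N_I(z)$. So $\cV_I(z)$ is the closure of the image of $\cV(w)$, which proves (1).

In (2) we have $N(zx)=N(x)\oplus x^{-1}N_I(z)$ and $x^{-1}B_Lx\subset B^\vee$. The space $xN(x)$ is the intersection of $x\fu$ with the sum of the weight lines for the negative roots outside $L$. Hence it is stable under $B_L$. It follows that $\cV(zx)$ is the closure of $B^\vee\cdot(N(x)\oplus x^{-1}\cV_I(z))$.
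\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:xue} and \ref{thm:fam}, the families are exactly the sets of representations attached to the nilpotent orbits. Moreover the special representations are the $E_\cO$.

List the two-sided cells as $\cc_1,\cc_2,\dots$, so that $d$ is weakly decreasing and each initial segment is closed upwards. This is possible by Proposition \ref{prop:deg}. Let $\cO_i$ be the orbit with $E_{\cO_i}=E_{\cc_i}$. By Lemma \ref{lem:stein}(1), $\dim\cO_i$ is weakly increasing. So $Y_i=\cO_1\cup\dots\cup\cO_i$ is closed.

The sum of the ideals $\End(E)$ over the families of $\cc_1,\dots,\cc_i$ now has two bases:
\[
\{L_w:w\in\cc_1\cup\dots\cup\cc_i\}\qquad\text{and}\qquad\{T_w:\cO(w)\subset Y_i\}.
\]
Fix a total order on $W$ refining the Bruhat order. By triangularity, each of the two index sets is the set of smallest elements in the supports of the nonzero members of this ideal. So the index sets are equal, and $\cc_i=\{w:\cO(w)=\cO_i\}$. This proves (1) and (2).

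We prove (3) by induction on $n$. It is clear in types $B_1$, $C_1$ and $D_2$, where both partitions consist of singletons. Let $\cc$ be a two-sided cell of shape $\mu$. By Proposition \ref{prop:pf}(1) and Lemma \ref{lem:stein}(2), the left cells and the fibres of $\cV$ both divide $\cc$ into $\dim E_\cc$ parts. So it is enough to show that one of these partitions refines the other.

Suppose that $\mu$ is not split, and let $x,y\in\cc$ satisfy $\cV(x)=\cV(y)$. By Lemma \ref{lem:compat}(1) and induction, their right parts in $W_{n-1}$ lie in the same left cell. Theorem \ref{thm:knuth}(1) gives $x\sim_Ly$.

Suppose that $\mu$ is split. By Lemma \ref{lem:compat}(2) and induction, $W_{n-1}$-moves preserve $\cV$. In type $A_2$ one sees directly that $\cV(s)=\cV(ts)$, so Knuth relations preserve $\cV$ as well. By Theorem \ref{thm:knuth}(2), $\cV$ is constant on left cells.
\end{proof}

\section{Technical Lemmas}\label{sec:tech}

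It remains to prove the two positivity statements of Section 3. For the first we follow the method of \cite{LL,RW,Wi}.

\begin{proof}[Proof of Lemma \ref{lem:smith}]
It is enough to treat a single step, so let $\Phi'=\{\gamma:\langle\gamma,\chi\rangle\text{ even}\}$. Take $G$ adjoint, with maximal torus $T\subset B$. Let $H=\mathbb C^\times$ act on $G/B$ through $\chi$, and put $k=\mathbb F_2$. The connected centralizer $G'$ of $\chi(-1)$ has root system $\Phi'$ and Borel subgroup $B'=B\cap G'$. The variety $Y=G'xB/B$ is a component of the fixed locus of $-1\in H$. It is isomorphic to $G'/B'$, and its $T$-fixed points are indexed by $W'x$.

Let $\pi:X\to G/B$ be a Bott--Samelson map such that a shift of $\cE_w$ is a summand of $\pi_*k$. We normalize all parity sheaves to be even. Let $X'$ be the fixed locus of $-1$ in $\pi^{-1}(Y)$, and let $\pi':X'\to Y$ be the induced map. The variety $X'$ is smooth and projective, and has finitely many $T$-fixed points.

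The preimage in $X'$ of a $B'$-orbit on $Y$ is a union of Bia\l ynicki-Birula cells. It is also the product of that orbit with a fibre of $\pi'$. Hence the fibres of $\pi'$ have only even cohomology. Therefore $\pi'_*k$ is a $B'$-equivariant even complex. So it is a direct sum of even shifts of the indecomposable parity sheaves $\cE'_z$ on $Y$ \cite{JMW}.

Write $H^*_H(\mathrm{pt},k)=k[\tau]$, with $\tau$ of degree $2$. Let $\mathcal D$ be the category whose objects are the $H$-equivariant constructible complexes on $Y$, and whose morphism spaces are the degree zero parts of $\Ext^*_H(-,-)[\tau^{-1}]$. The stabilizers of $H$ on $\pi^{-1}(Y)\setminus X'$ are finite of odd order. So a power of $\tau$ annihilates the cone of the restriction map $(\pi_*k)|_Y\to\pi'_*k$, and this map is invertible in $\mathcal D$. Consequently $\cE_w|_Y$ is a retract in $\mathcal D$ of a direct sum of objects $\cE'_z$.

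We claim that each $\cE'_z$ has a local endomorphism ring in $\mathcal D$. This sheaf is equivariant for the maximal torus $T'$ of the adjoint group of $G'$. By parity, its $T'$-equivariant $\Ext$ algebra is free over $H^*_{T'}(\mathrm{pt},k)$. The $H$-equivariant and the ordinary $\Ext$ algebras are obtained from it by base change. The image of $\chi$ in $T'$ is twice a cocharacter, so the map $H^2_{T'}(\mathrm{pt},k)\to H^2_H(\mathrm{pt},k)$ is zero. Thus
\[
\Ext^*_H(\cE'_z,\cE'_z)\cong\Ext^*(\cE'_z,\cE'_z)\otimes k[\tau]
\]
as algebras. The endomorphism ring in $\mathcal D$ is therefore $\Ext^*(\cE'_z,\cE'_z)$ with its grading forgotten. A finite-dimensional graded algebra whose degree zero part is local is itself local. This proves the claim.

By the Krull--Schmidt theorem, $\cE_w|_Y$ is isomorphic in $\mathcal D$ to a direct sum of objects $\cE'_z$. Take the equivariant stalk at a $T$-fixed point and invert $\tau$. For an even complex, the result is a free $k[\tau^{\pm1}]$-module whose rank is the total dimension of the ordinary stalk. Comparing ranks proves the lemma.
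\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:heat}]
For a function $f$ on $\Z^n$ and a point $x\in\Z^n$, put $f^\sharp(x)=\sum_{u\in W}f(ux)u$. Then $f^\sharp(gx)=f^\sharp(x)g^{-1}$ for $g\in W$. Call $f$ \emph{positive} if $f^\sharp(x)\in\cC$ for every dominant $x$. The delta function at a regular dominant point is positive, because $1\in\cC$.

Let $\Delta$ be the adjacency operator of the lattice $\Z^n$. We claim that it preserves positivity. Let $x$ be dominant, with stabilizer $W_I$. We have $(\Delta f)^\sharp(x)=\sum_yf^\sharp(y)$, summed over the neighbours $y=x\pm e_i$. Every root is proportional to some $e_i$ or $e_i\pm e_j$. So a root which is strictly positive at $x$ is nonnegative at every neighbour of $x$. Hence each $W_I$-orbit of neighbours contains a dominant point $y$. The contribution of this orbit is a positive multiple of
\[
f^\sharp(y)\sum_{g\in W_I}g .
\]
If $f$ is positive, this is a product of two elements of $\cC$, and so lies in $\cC$. The claim follows.

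Consequently $e^{t\Delta}\delta_{x'}$ is positive for all $t\ge0$ and all regular dominant $x'$. Up to a scalar, it is the transition function of the continuous-time simple random walk on $\Z^n$. Let $t\to\infty$, and choose dominant $x$ and regular dominant $x'$ with $x/\sqrt t\to v$ and $x'/\sqrt t\to2v'$. By the local limit theorem,
\[
\frac{(e^{t\Delta}\delta_{x'})(ux)}{(e^{t\Delta}\delta_0)(0)}\ \longrightarrow\ e^{-|uv-2v'|^2/4}=e^{-|v|^2/4-|v'|^2}\,e^{\langle uv,v'\rangle}.
\]
As $\cC$ is closed, it contains $\sum_ue^{\langle uv,v'\rangle}u$. The argument used only that $\cC$ is closed under multiplication and contains the sums over standard parabolic subgroups. It therefore applies to the Kazhdan--Lusztig basis too.
\end{proof}

\end{document}
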